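\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mdframed,algorithm}
\usepackage[noend]{algpseudocode}
\usepackage[colorlinks]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{assumption}[theorem]{Assumption}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\E}{\mathbf E}
\newcommand{\eps}{\epsilon}
\newcommand{\cN}{\mathcal N}
\newcommand{\cA}{\mathcal A}
\newcommand{\cF}{\mathcal F}
\newcommand{\cK}{\mathcal K}
\newcommand{\cP}{\mathcal P}
\newcommand{\cT}{\mathcal T}
\newcommand{\cW}{\mathcal W}
\newcommand{\cY}{\mathcal Y}
\newcommand{\poly}{\mathrm{poly}}
\newcommand{\dist}{\operatorname{dist}}
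\newcommand{\tail}{\operatorname{tail}}
\newcommand{\fr}{\mathrm F}
\newcommand{\op}{\mathrm{op}}
\newcommand{\dtv}{d_{\mathrm{TV}}}

\title{Properly Learning Arbitrary Gaussian Mixtures\\ with Nearly Optimal Robustness}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider proper learning of a mixture of $k$ Gaussians in $\R^d$ when an $\eps$-fraction of the samples is adversarial. For every fixed $k$, we give a polynomial-time algorithm whose output is \emph{itself a mixture of $k$ Gaussians} and has total variation error $\eps\cdot\mathrm{polylog}(1/\eps)$. No assumption is made on the weights or on separation, and the covariances may be arbitrary nonsingular matrices. The best previous proper learner had error $\eps^{c_k}$ for a small constant $c_k$. Our main tool is a rounding theorem, which converts a sum of polynomials times Gaussians that is $\eta$-close to a mixture into a mixture that is $O(\eta)$-close. It rests on a dimension reduction for covariance matrices of arbitrary rank that loses only a constant factor.
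\end{abstract}

\tableofcontents

\section{Introduction}

Algorithmic robust statistics asks which distributions can be learned efficiently when part of the data is chosen by an adversary. Its first results \cite{DKK16,LRV16} concerned a single high-dimensional Gaussian. In particular, \cite{DKK16} showed that if an $\eps$-fraction of the samples is corrupted, one can still find a Gaussian within total variation distance $\tilde O(\eps)$ of the true one. This guarantee has two desirable features. The error is nearly optimal, since $o(\eps)$ is impossible. The algorithm is also \emph{proper}: its output belongs to the model being learned.

For mixtures of $k$ Gaussians ($k$-GMMs), these two features have been obtained only one at a time. Bakshi et al.\ \cite{BDJ22} gave a proper learner for arbitrary mixtures with error $O(\eps^{c_k})$, where $c_k>0$ is a small constant depending on $k$. Liu and Moitra \cite{LM22} reached error $\tilde O(\eps)$ for well-conditioned mixtures whose weights are bounded below by a constant. Their learner is improper. It outputs a function $\sum_j p_jB_j$, where the $B_j$ are Gaussian densities and the $p_j$ are polynomials.

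There is a concrete obstacle to having both. Two $k$-GMMs at distance $\eps$ may have components that are $\eps^{O(1/k)}$ apart (see \cite{MV10,LM22}). A nearly optimal proper learner must therefore output components that may each be quite inaccurate, but whose errors cancel. This amounts to approximately solving a polynomial system in about $kd^2$ unknowns. Liu and Moitra observed that this system has no apparent structure to exploit, and relaxed it to the improper problem for that reason.

We show that the system does have such structure. A subspace of constant dimension, computable from the data, contains a solution that is optimal up to a constant factor. Combined with a filtering step whose normalization resembles that of Diakonikolas, Kane, Lee, Pensia and Pittas \cite{DKLPP23}, this gives a learner that is both proper and nearly optimally robust.

\subsection{Our Results}

\begin{definition}[Corruption model]\label{def:corruption}
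An $\eps$-corrupted set of $n$ samples from $M$ is obtained by drawing $n$ independent points from $M$ and letting an adversary, who sees all of them, replace at most $\eps n$ by arbitrary points.
\end{definition}

\begin{theorem}[Proper Learning with Nearly Optimal Robustness]\label{thm:main}
For every $k$ there are a constant $C_k$ and an algorithm with the following guarantee. Let $M=\sum_{i=1}^k w_i\cN(\mu_i,\Sigma_i)$ be a mixture on $\R^d$ with $\kappa^{-1}I\preceq\Sigma_i\preceq\kappa I$ and $|\mu_i|^2\le\kappa$. The algorithm receives $\kappa\ge2$, $\eps,\delta\in(0,1/2)$, and an $\eps$-corrupted set of
\[
n=C_k\big((d+1)^{\poly(k)}+\log(1/\delta)\big)/\eps^2
\]
samples from $M$. It runs in time $C_k(d/\eps)^{\poly(k)}\poly(\log\kappa,\log(1/\delta))$. With probability at least $1-\delta$, it outputs a $k$-GMM $\widehat M$ with
\[
\dtv(\widehat M,M)\le C_k\,\eps\log^{\poly(k)}(1/\eps).
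\]
\end{theorem}

The parameter $\kappa$ affects neither the sample size nor the error, and it may be exponentially large. Some logarithmic loss in the error is unavoidable for efficient Statistical Query algorithms, already when $k=1$ \cite{DKS17}.

Properness comes from the next theorem, in which no samples appear and the loss is only a constant factor.

\begin{theorem}[Rounding to a Proper Hypothesis]\label{thm:round}
For all $k,D$ there are a constant $C$ and an algorithm with the following guarantee. The input is $\eta,\delta\in(0,1/2)$ and a function $f=\sum_{j=1}^kp_jB_j$, where the $B_j$ are Gaussian densities and the $p_j$ are polynomials of degree at most $D$. Suppose that $\|f-M\|_1\le\eta$ for some $k$-GMM $M$. Then, with probability at least $1-\delta$, the algorithm outputs a $k$-GMM $\widehat M$ with $\|\widehat M-M\|_1\le C\eta$. Its running time is $C(d/\eta)^{\poly(k,D)}\poly(1/\delta)$.
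\end{theorem}

We note three limitations. Unlike \cite{BDJ22}, we do not treat singular covariances. Our dependence on the dimension is $d^{\poly(k)}$, whereas theirs is $d^{O(k)}$. Finally, $C_k$ comes from a compactness argument, and we give no explicit bound on it.

\subsection{Overview of Techniques}

\paragraph{Rounding.} Suppose that all components are close to $\cN(0,I)$. The generating function of the Hermite moments is then $F(z)=\sum_iw_i\exp(\mu_i\cdot z+\frac12z^\top S_iz)$, where $S_i=\Sigma_i-I$, and it suffices to match its low-degree terms. If all $S_i$ vanish, we can project the means onto a subspace $U$ found from the moment tensors. This replaces $F(z)$ by $F(\Pi_Uz)$, which does not amplify errors. No such substitution is available when the $S_i$ have high rank.

We proceed in two steps. First, Hessians of $F$ at random points reveal combinations of the $S_i$ up to low-rank terms. We delete the part of each $S_i$ that these Hessians miss. The first-order effect of the deletion is $O(\eta)$ by construction, and positivity of the weights shows that the second-order effect is $O(\eta)$ as well.

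What remains is a known space $\cW$ of matrices and a few unknown vectors. We would like to project these vectors while keeping $\cW$ fixed. This could destroy cancellations between the vectors and nearly low-rank members of $\cW$. We prevent that by making $U$ capture the low-rank part of \emph{every} matrix in $\cW$ at once. A Hessian computation then bounds all higher-order effects of the projection by the first-order one.

\paragraph{Filtering.} To obtain the function $f$ that is rounded, we robustly estimate the means of certain test functions. This requires control of their variances, which depend on the distribution being learned. The same circularity is the central difficulty of \cite{DKLPP23}. It is resolved there by normalizing with a known distribution that dominates the inliers. After normalization the variances are bounded in advance, and a single top eigenvalue certifies the estimate.

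In \cite{DKLPP23} the dominating distribution is the current dataset. We use the \emph{unweighted} average $\nu$ of the components of the current hypothesis, and take the functions $\sum_jp_jB_j/\nu$ as tests. Outside a negligible set, $\nu$ dominates the target up to a polylogarithmic factor, however small the weights are.

\paragraph{Annealing.} Filtering needs a hypothesis that is already close to the target. We obtain one by first adding so much Gaussian noise to the data that the mixture looks like a single Gaussian. We then lower the noise slowly. Each step moves the target by at most $\eps$, and one round of filtering and rounding restores the accuracy. No clustering of the samples is needed.

\subsection{Related Work}

Without outliers, arbitrary $k$-GMMs were first learned in polynomial time in \cite{MV10,BS10}. Robust algorithms were given in \cite{Kan21} for two components of equal weight, and in \cite{LM21,BDJ22} for general $k$. The algorithm of \cite{DKLPP23} replaces the sum-of-squares step of \cite{BDJ22} by a spectral one, without improving the error. Proper learning at nearly the best error is known in one dimension \cite{LS17}. For identity covariances, bounded means and no outliers, He and Cheng \cite{HC26} recently gave an efficient proper estimator attaining the optimal rate of \cite{DWYZ23}.

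Several of our ingredients come from earlier work. Contracting moment tensors at random to find covariances up to low-rank errors is due to \cite{BDJ22}. Projecting a tensor onto the range of its flattening is the truncated higher-order SVD \cite{DDV00}. The differential operators in the appendix are from \cite{LM21}. Lemma~\ref{lem:local} is a form of the strong observability theorem of \cite{LM22}, and expanding around rough components is also their idea. The use of the relation between means and covariances of test functions follows \cite{DKK16,LM22}. Warm starts across noise levels appear in \cite{GKL24}.

\subsection{Organization}

Section~\ref{sec:prelim} contains notation, the deterministic condition on the samples, and structural facts about sums of Gaussians. Section~\ref{sec:iter} analyzes one iteration of the algorithm and proves Theorem~\ref{thm:round}. Section~\ref{sec:main} proves Theorem~\ref{thm:main}, and Section~\ref{sec:app} applies it to clean data. The structural facts are proved in the appendix.

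\section{Preliminaries}\label{sec:prelim}

\subsection{Basic Notation}

We identify distributions with their densities, and write $\gamma=\cN(0,I)$ and $\gamma_\sigma=\cN(0,\sigma^2I)$. All Gaussians are nonsingular, and a $k$-GMM has at most $k$ components. The Euclidean norm is $|\cdot|$, and $x\cdot y=\sum_ix_iy_i$ also for complex vectors. For a real matrix $W$, $\tail_\rho(W)$ is its Frobenius distance to the matrices of rank at most $\rho$. Algorithms use real arithmetic, including exponentials, eigendecompositions and Gaussian sampling.

A \emph{$(K,D)$-sum} is an expression $f=\sum_jp_jG_j$ with at most $K$ terms, where the $G_j$ are Gaussians and the $p_j$ are real polynomials of degree at most $D$. We always have $K\ge2$, and we set
\[
N=N(K,D)=2K^2(D+1)^2,\qquad A=A(K,D)=2KN .
\]
The letters $C,c$ denote positive constants that depend only on $k,K,D$ and may change from line to line. Subscripts such as $C_R$ record further dependence.

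For $G=\cN(\mu,\Sigma)$, let $H_G$ be the second moment matrix of $(x,1)$ under $G$. Following \cite{CO90}, put
\[
\dist(G,G')=\big\|\log\big(H_G^{-1/2}H_{G'}H_G^{-1/2}\big)\big\|_\fr .
\]
This is a metric \cite[Chapter 6]{Bha07}, and it is invariant under invertible affine maps of $\R^d$. The \emph{$\Delta$-clusters} of a sum $f$ are the connected components of the graph joining $G_i$ to $G_j$ when $\dist(G_i,G_j)<\Delta$. For a set $I$ of indices, $f_I=\sum_{j\in I}p_jG_j$.

Throughout, $z$ is a standard complex Gaussian vector, with $\E|z_i|^2=1$. For a function $h$ on $\C^d$ we write $\|h\|=(\E|h(z)|^2)^{1/2}$, and $h_m$ for its homogeneous part of degree $m$.

Given a reference Gaussian $B$, choose affine coordinates in which $B=\gamma$. The \emph{(Bargmann) transform} of $f$ is $F(z)=\int f(x)e^{z\cdot x-z\cdot z/2}\,dx$. The transform of $\cN(\mu,I+S)$ is $e^{q}$, where
\[
q(z)=\mu\cdot z+\tfrac12z^\top Sz .
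\]
We identify $q$ with $(\mu,S)$ and put $|q|=|\mu|+\|S\|_\fr$. The transform of $p\,\cN(\mu,I+S)$ is $e^q$ times a polynomial of degree at most $\deg p$.

The generating function of the Hermite polynomials gives $\|F_m\|^2=\sum_{|\alpha|=m}(\int f\,\mathrm{He}_\alpha)^2/\alpha!$. If $f/\gamma\in L^2(\gamma)$, then $\|F_m\|$ is therefore the norm of its degree-$m$ Hermite component. We define the moment norm
\begin{equation}\label{eq:moment}
[f]_B=\Big(\sum_{m<N}\|F_m\|^2\Big)^{1/2}=\sup\Big\{\int fp:\ \deg p<N,\ \|p\|_{L^2(B)}\le1\Big\}.
\end{equation}

\subsection{Miscellaneous Facts}

The first fact is verified in Appendix~\ref{app:dist}.

\begin{fact}\label{fact:dist}
Let $G=\cN(\mu,\Sigma)$ and $G'=\cN(\mu',\Sigma')$.
\begin{enumerate}
\item[(a)] If both are within distance $R$ of $\gamma$, then $\dist(G,G')$ and $|\mu-\mu'|+\|\Sigma-\Sigma'\|_\fr$ agree up to a factor $C_R$. There is an absolute $c_0>0$ such that $|\mu|+\|\Sigma-I\|_\fr\le c_0$ implies $\dist(G,\gamma)\le1$.
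\item[(b)] $\|G-G'\|_1\le C\dist(G,G')$.
\item[(c)] For each $\omega>0$ there is $R(\omega)$ such that $\dist(G,G')\ge R(\omega)$ implies $\int\min(G,G')\le\omega$.
\end{enumerate}
\end{fact}

\begin{fact}\label{fact:poly}
Let $g,h$ be polynomials in $z$ of degree at most $m$, and let $\beta>0$.
\begin{enumerate}
\item[(a)] $(\E|h|^u)^{1/u}\le C_mu^{m/2}\|h\|$ for $u\ge2$. Hence $\|gh\|\le C_m\|g\|\|h\|$. The same holds for polynomials in real Gaussian variables.
\item[(b)] $|h(z)|\ge c_{m,\beta}\|h\|$ with probability at least $1-\beta$.
\item[(c)] $\E|\nabla h|^2\le m\|h\|^2$ and $\E\|\nabla^2h\|_\fr^2\le m^2\|h\|^2$. Also $\|\mu\cdot z\|=|\mu|$, and $\|z^\top Sz\|^2=2\|S\|_\fr^2$ for symmetric $S$.
\item[(d)] Fix a space of such polynomials of dimension at most $t$, and draw $z_1,\dots,z_t$ independently. With probability at least $1-\beta$, every $h$ in the space satisfies $\|h\|^2\le C_{m,t,\beta}\sum_j|h(z_j)|^2$.
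\end{enumerate}
\end{fact}
\begin{proof}
Part (a) is hypercontractivity \cite[Chapter 5]{Jan97}. Part (b) is the Carbery--Wright inequality \cite{CW01}, applied to the real or imaginary part. Part (c) holds because the monomials are orthogonal and $\|z^\alpha\|^2=\alpha!$.

For (d), we may assume that the dimension is $t$. Take an orthonormal basis $h^1,\dots,h^t$. The determinant of $(h^a(z_j))_{a,j}$ is a polynomial of norm $\sqrt{t!}$. By (b) and Markov's inequality, with probability $1-\beta$ it is bounded below while all entries are bounded above. This bounds the least singular value from below.
\end{proof}

\begin{fact}[{\cite[Theorem 10.5]{HMT11}}]\label{fact:hmt}
Let $W\in\R^{d\times d}$ and $\rho\ge2$. Let $Z\in\R^{d\times(\rho+2)}$ have independent standard Gaussian entries, and let $\Pi$ project onto the range of $WZ$. Then $\E\|(I-\Pi)W\|_\fr\le\sqrt{\rho+1}\,\tail_\rho(W)$. (If $d<\rho+2$, the left side is zero.)
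\end{fact}

\subsection{Deterministic Conditions}

Let $\cA$ be the family of sets $\{x:\sum_jp_j(x)e^{s_j(x)}>0\}$, with at most $2k^2$ terms, $\deg p_j\le2D$ and $\deg s_j\le2$.

\begin{definition}
A distribution $P$ is \emph{$\theta$-faithful} to $M$ if $|P(X)-M(X)|\le\theta$ for all $X\in\cA$.
\end{definition}

\begin{lemma}\label{lem:vc}
There is $v\le C(d+1)^{O(D+1)}$ such that the empirical distribution of $C(v+\log(1/\delta))/\eps^2$ independent samples from any $M$ is $\eps$-faithful to $M$ with probability at least $1-\delta$. If $P$ is $\theta$-faithful to $M$, then $P*\gamma_\sigma$ is $\theta$-faithful to $M*\gamma_\sigma$ for every $\sigma$.
\end{lemma}
\begin{proof}
Consider a family of sets with $W$ real parameters, whose membership is decided by $t$ arithmetic operations, exponentiations and comparisons. Its VC dimension is $\poly(W,t)$ \cite[Theorem 8.14]{AB99}. The first claim follows from this and the VC inequality \cite[Chapter 4]{DL01}. The second holds because $\cA$ is closed under translations.
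\end{proof}

\subsection{Facts Regarding Sums of Gaussians}

The following lemmas are proved in Appendix~\ref{app:sums}. In the first three, $f$ is a $(K,D)$-sum.

\begin{lemma}[Local sums]\label{lem:local}
There is $r_0=r_0(K,D)\in(0,1)$ with the following property. Let $u\ge4$, and suppose that all Gaussians of $f$ are within distance $r_0/u$ of $B$. Then $\|f/B\|_{L^u(B)}\le Cu^{N/2}[f]_B$. Moreover, $\|f\|_1$, $\|f/B\|_{L^2(B)}$ and $[f]_B$ agree up to a factor $C$.
\end{lemma}

\begin{lemma}[Clusters do not cancel]\label{lem:indep}
For $0<\Delta\le\Delta_0:=r_0/(4K)$, the $\Delta$-clusters $I$ of $f$ satisfy $\sum_I\|f_I\|_1\le C\Delta^{-A}\|f\|_1$.
\end{lemma}

\begin{lemma}[Normalization]\label{lem:norm}
Let $\nu$ be the unweighted average of the Gaussians of $f$. Then $\|f/\nu\|_{L^u(\nu)}\le Cu^{2A}\|f\|_1$ for all $u\ge4$.
\end{lemma}

\begin{lemma}[Expansion around a nearby mixture]\label{lem:approx}
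Let $D=4A(2k,0)$. Let $H,M$ be $k$-GMMs with $\|H-M\|_1\le\eta$, and suppose that all weights of $M$ are at least $w\ge C\eta$. Then some $(k,D)$-sum $f$ on the components of $H$ satisfies $\|f-M\|_1\le C\eta^2/w$.
\end{lemma}

\section{Analysis of a Single Iteration of the Algorithm}\label{sec:iter}

From now on $K=2k$. In Sections~\ref{sec:reduce} and~\ref{sec:round} the degree $D$ is arbitrary. Elsewhere $D=4A(2k,0)$ and $A=A(2k,D)$, both of which are $\poly(k)$.

Put $u=4\log(1/\eps)$, and let $\Lambda=Cu^{2A}\ge1$ be the factor in Lemma~\ref{lem:norm}. We assume that $\eps$ is below a small constant depending on $k$, since Theorem~\ref{thm:main} is otherwise trivial.

\begin{algorithm}[h]
\caption{Proper robust learning of a $k$-GMM}\label{alg:main}
\begin{algorithmic}[1]
\State \textbf{Input}: the empirical distribution $P_0$ of the corrupted samples.
\State \textbf{Constants}: $\Gamma=C_2\Lambda^6$, with $C_2$ large, and $C_1$ from Lemma~\ref{lem:filter}.
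\For{$j=0,\dots,k$, each value repeated $O(\log(1/\delta))$ times}
\State $\theta\gets(2k+3)\eps\Gamma^j$, \ $\sigma^2\gets C\kappa d/\eps^2$, \ $H\gets\gamma_\sigma$.
\While{$\sigma^2>c\eps/(\kappa d)$}
\State $\sigma^2\gets(1-c\eps/d)\sigma^2$.
\State Let $P$ be the empirical distribution of fresh draws from $P_0*\gamma_\sigma$.
\State $f\gets\textsc{Filter}(P,\text{components of }H,\theta)$. \Comment{Lemma~\ref{lem:filter}}
\State $H\gets\textsc{Round}(f,C_1\Lambda^3\theta)$. \Comment{Theorem~\ref{thm:round}}
\EndWhile
\State Add $H$ to a list.
\EndFor
\State \Return the member of the list chosen by the minimum distance test of Section~\ref{sec:main}.
\end{algorithmic}
\end{algorithm}

The filtering step is analyzed under the following assumption, which Section~\ref{sec:main} verifies by induction.

\begin{mdframed}
\begin{assumption}[Setting of one filtering step]\label{ass}\leavevmode
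\begin{itemize}
\item $\eps\le\theta\le\Lambda^{-3}/4$, and $P$ is a finitely supported distribution that is $\theta$-faithful to a distribution $M$.
\item $\nu$ is the average of at most $k$ known Gaussians $B_j$, and $\cF=\{\sum_jp_jB_j/\nu:\deg p_j\le D\}$.
\item Some $\varphi^*\in\cF$ satisfies $\|M^*-M\|_1\le\theta$, where $M^*=\varphi^*\nu$.
\item $\psi=(\psi_1,\dots,\psi_{n_0})$ is an orthonormal basis of $\cF$ in $L^2(\nu)$. We put $\tau=e^2\Lambda^2$, $a^*=\int\psi\,dM^*$ and $\Sigma^*=\int\psi\psi^\top dM^*$. Thus $\varphi^*=a^*\cdot\psi$.
\end{itemize}
\end{assumption}
\end{mdframed}

Normalizing by $\nu$ gives bounds that do not depend on $M$. By Lemma~\ref{lem:norm}, every $\varphi\in\cF$ has $\|\varphi\|_{L^u(\nu)}\le\Lambda\|\varphi\|_{L^1(\nu)}$. In particular, $|a^*|\le\|\varphi^*\|_{L^u(\nu)}\le2\Lambda$.

For $Y\succeq0$ of trace one, let $h_Y=\psi^\top Y\psi$. This is a convex combination of squares of unit vectors of $\cF$, so $\|h_Y\|_{L^{u/2}(\nu)}\le\Lambda^2$ and $\nu(h_Y>\tau)\le\eps^4$. H\"older's inequality with exponents $4,4,2$ gives
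\begin{equation}\label{eq:tail}
\int_{h_Y>\tau}(1+h_Y)|\varphi^*|\,d\nu\le4\Lambda^3\eps^2\le\theta .
\end{equation}
The superlevel sets of $h_Y$ and of members of $\cF$ lie in $\cA$, and $P$ and $M^*$ differ by at most $2\theta$ on each of them. Hence $P(h_Y>\tau)\le3\theta$. If $\chi$ is one of these functions clipped to $[-t,t]$, integrating over superlevel sets gives
\begin{equation}\label{eq:clip}
\Big|\int\chi\,dP-\int\chi\,dM^*\Big|\le Ct\theta .
\end{equation}

\subsection{Certificate Lemma: A Small Top Eigenvalue Implies Accuracy}

For a measure $Q$, write $a_Q=\int\psi\,dQ$ and $\Sigma_Q=\int\psi\psi^\top dQ$.

\begin{lemma}\label{lem:cert}
Make Assumption~\ref{ass}. Let $0\le Q\le P$ have mass at least $1-6\theta$, and suppose that $\lambda_{\max}(\Sigma_Q-\Sigma^*)\le\beta$ with $\beta\ge0$. Then $|a_Q-a^*|\le C(\sqrt{\theta\beta}+\Lambda\theta)$.
\end{lemma}
\begin{proof}
Fix a unit vector $v$. Let $\varphi=v\cdot\psi$, and let $\bar\varphi$ be $\varphi$ clipped to $[-\sqrt\tau,\sqrt\tau]$. By \eqref{eq:tail} and \eqref{eq:clip} with $Y=vv^\top$,
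\[
\int\bar\varphi^2dQ\ge\int\varphi^2dM^*-C\tau\theta,\qquad
\Big|\int\bar\varphi\,dQ-\int\varphi\,dM^*\Big|\le C\sqrt\tau\,\theta .
\]
The first inequality gives $\int(\varphi-\bar\varphi)^2dQ\le\int(\varphi^2-\bar\varphi^2)\,dQ\le\beta+C\tau\theta$. The function $\varphi-\bar\varphi$ is supported on a set of $Q$-mass at most $3\theta$. By Cauchy--Schwarz, $\int|\varphi-\bar\varphi|\,dQ\le\sqrt{3\theta(\beta+C\tau\theta)}$. Adding the second inequality finishes the proof.
\end{proof}

\subsection{Filtering: Finding an Improper Hypothesis}

\begin{lemma}[Filtering]\label{lem:filter}
Make Assumption~\ref{ass}. In time $C(d/\eps)^{\poly(k)}\poly(|\mathrm{supp}\,P|,1/\delta)$ one can compute a $(k,D)$-sum $f$ that satisfies $\|f-M\|_1\le C_1\Lambda^3\theta$ with probability at least $1-\delta$.
\end{lemma}
\begin{proof}
Suppose first that integrals against $\nu$ are known exactly. Define the linear map $\Sigma(a)=\int(a\cdot\psi)\psi\psi^\top d\nu$. Then $\Sigma^*=\Sigma(a^*)$, and $\|\Sigma(a)\|_\op\le\Lambda^3|a|$ by H\"older's inequality.

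Let $\Omega$ be the set of measures $0\le Q\le P$ of mass at least $1-6\theta$ supported on $\{|\psi|^2\le2n_0\tau\}$. We minimize the convex function
\[
J(Q)=\lambda_{\max}\big(\Sigma_Q-\Sigma(a_Q)\big)
\]
over $\Omega$ to additive accuracy $\theta$, and output $f=(a_Q\cdot\psi)\nu$. This is a semidefinite program with polynomially bounded coefficients.

\emph{The minimum is small.} Given $Y\succeq0$ of trace one, restrict $P$ to $\{h_Y\le\tau\}\cap\{|\psi|^2\le n_0\tau\}$. The second set is $\{h_{I/n_0}\le\tau\}$, so the resulting $Q$ lies in $\Omega$. By \eqref{eq:tail} and \eqref{eq:clip},
\[
\langle Y,\Sigma_Q\rangle\le\int\min(h_Y,\tau)\,dP\le\langle Y,\Sigma^*\rangle+C\tau\theta .
\]
By the minimax theorem, a single $Q^*\in\Omega$, supported on $\{|\psi|^2\le n_0\tau\}$, has $\lambda_{\max}(\Sigma_{Q^*}-\Sigma^*)\le C\tau\theta$. Lemma~\ref{lem:cert} gives $|a_{Q^*}-a^*|\le C\Lambda\theta$. Hence $J(Q^*)\le C\Lambda^4\theta$.

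\emph{The minimizer is accurate.} Let $Q$ be the computed measure and $\xi=|a_Q-a^*|$. Then $\lambda_{\max}(\Sigma_Q-\Sigma^*)\le C(\Lambda^4\theta+\Lambda^3\xi)$. Lemma~\ref{lem:cert} gives $\xi\le C\Lambda^2\theta+C\sqrt{\Lambda^3\theta\xi}$, so $\xi\le C\Lambda^3\theta$. Finally, $\|f-M\|_1\le\xi+\theta$.

\emph{Estimating the integrals.} Replace $\nu$-integrals by averages over $\poly(n_0,1/\eps,1/\delta)$ draws from $\nu$. Sixth moments of the $\psi_i$ are at most $\Lambda^6$. By Chebyshev's inequality, with probability $1-\delta$ the empirical Gram matrix $\widehat G$ of $\psi$ has $\|\widehat G-I\|_\op\le\theta$, and the empirical version of $\Sigma(\cdot)$ has $\|\widehat\Sigma(a)-\Sigma(a)\|_\op\le\theta|a|$ for all $a$.

Orthonormalizing the spanning set $\{x^\alpha B_j/\nu\}$ empirically yields $\widehat G^{-1/2}\psi$, up to a rotation. With this basis, $Q^*$ remains feasible and three things change:
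\begin{itemize}
\item $\Sigma(a_Q)$ becomes $\widehat\Sigma(\widehat G^{-1}a_Q)$, a change of at most $C\Lambda^3\theta(\Lambda+|a_Q-a^*|)$;
\item the matrix in $J$ is conjugated by $\widehat G^{-1/2}$, which changes a nonnegative upper bound on its top eigenvalue by a factor of at most $2$;
\item the output coefficients become $\widehat G^{-1}a_Q$, a change of at most $C\theta(\Lambda+\xi)$.
\end{itemize}
The bounds above absorb all three changes.
\end{proof}

\subsection{Dimension Reduction: A Small Subspace Contains a Good Mixture}\label{sec:reduce}

This subsection contains the main new argument. Its conclusion is not that the subspace approximates the components, which is impossible at accuracy $\eta$. It is that the subspace contains \emph{other} components that produce almost the same mixture.

\begin{proposition}[Dimension Reduction]\label{prop:reduce}
Let $F=\sum_{i=1}^kw_ie^{q_i}$, where $w_i\ge0$, $\sum_iw_i\le1$, and $q_i=(\mu_i,S_i)$ has $|q_i|\le1$. Suppose that we are given homogeneous polynomials $\widehat F_m$ with $\|\widehat F_m-F_m\|\le\eta$ for all $m<N$. Algorithm~\ref{alg:sub} returns a space $\cT$ of dimension $\poly(k,N)$. With probability at least $0.9$, there are $q_i''\in\cT$ with $|q_i''|\le C|q_i|$ such that $F''=\sum_iw_ie^{q_i''}$ satisfies $\|F''_m-F_m\|\le C\eta$ for all $m<N$.
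\end{proposition}

\begin{algorithm}[h]
\caption{Finding the subspace}\label{alg:sub}
\begin{algorithmic}[1]
\State $t\gets7k^3$, \ $\rho\gets2(t+2kN)$.
\State Draw complex Gaussian vectors $z_1,\dots,z_k$ and $z_1',\dots,z_t'$, and a real Gaussian $Z\in\R^{d\times(\rho+2)}$.
\State Let $\cW$ be spanned by the real and imaginary parts of $\nabla^2\widehat F_m(z_j)$, for $m<N$ and $j\le k$.
\State Let $U\subseteq\R^d$ be spanned by the real and imaginary parts of $\nabla\widehat F_m(z_j')$ and $Wz_j'$, and the columns of $WZ$, for $m<N$, $j\le t$ and $W\in\cW$.
\State \Return $\cT=U\times(\cW+\mathrm{Sym}^2U)$, where $\mathrm{Sym}^2U$ is the space of symmetric matrices with range in $U$.
\end{algorithmic}
\end{algorithm}

We have $\dim\cW\le2kN$, which gives the bound on $\dim\cT$. Let $\Pi$ be the orthogonal projection onto $U$. We first show that $U$ captures the low-rank part of all of $\cW$. The proof uses a barycentric spanner \cite{AK08}.

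\begin{lemma}\label{lem:range}
With probability at least $0.99$ over $Z$, every $W\in\cW$ satisfies $\|(I-\Pi)W\|_\fr\le C\tail_\rho(W)$.
\end{lemma}
\begin{proof}
Let $s=\dim\cW$ and fix $\lambda>0$. The set $\{W\in\cW:\tail_\rho(W)+\lambda\|W\|_\fr\le1\}$ is a compact neighborhood of $0$ in $\cW$. Choose $W^1,\dots,W^s$ in it with the largest absolute determinant. By Cramer's rule, every member of the set is a combination of the $W^j$ with coefficients in $[-1,1]$.

By Fact~\ref{fact:hmt} and Markov's inequality, $\sum_j\|(I-\Pi)W^j\|_\fr\le100s\sqrt{\rho+1}$ with probability at least $0.99$. By homogeneity, with that probability,
\[
\|(I-\Pi)W\|_\fr\le100s\sqrt{\rho+1}\,\big(\tail_\rho(W)+\lambda\|W\|_\fr\big)\qquad\text{for all }W\in\cW .
\]
These events decrease as $\lambda\downarrow0$, so their intersection also has probability at least $0.99$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:reduce}]
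\textbf{Step 1: the high-rank parts.}
Let $\cY$ be spanned by the $\mu_i$ and the real and imaginary parts of the vectors $S_iz_j$. Then $\dim\cY\le3k^2$. Let $\cK$ be spanned by the matrices $yv^\top+vy^\top$ with $y\in\cY$ and $v\in\R^d$. Let $\Psi$ be the orthogonal projection of symmetric matrices onto $(\cW+\cK)^\perp$, extended complex-linearly. These objects are used only in the analysis. Define
\[
E_i=\Psi S_i,\qquad S_i'=S_i-E_i,\qquad q_i'=(\mu_i,S_i'),\qquad F'=\sum_iw_ie^{q_i'} .
\]
Both $E_i$ and $S_i'$ have Frobenius norm at most $\|S_i\|_\fr$. We will show that
\begin{equation}\label{eq:step1}
\|F'_m-F_m\|\le C\eta\qquad(m<N).
\end{equation}

We have $\nabla^2F=\sum_iw_ie^{q_i}(S_i+\nabla q_i\nabla q_i^\top)$. At a point $\lambda z_j$, the vector $\nabla q_i=\mu_i+\lambda S_iz_j$ lies in the complex span of $\cY$, so $\Psi$ annihilates the rank-one term. Comparing coefficients of $\lambda^m$ gives
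\[
\Psi\nabla^2F_{m+2}(z_j)=\Xi_m(z_j),\qquad\text{where}\quad\Xi_m(z)=\sum_iw_i\,(e^{q_i})_m(z)\,E_i .
\]
For $m+2<N$, $\Psi$ also annihilates $\nabla^2\widehat F_{m+2}(z_j)$. Therefore $\|\Xi_m(z_j)\|_\fr\le\|\nabla^2(F_{m+2}-\widehat F_{m+2})(z_j)\|_\fr$. With probability $0.99$ all these quantities are at most $C\eta$, by Fact~\ref{fact:poly}(c) and Markov's inequality.

Although the $E_i$ depend on the $z_j$, each entry of $\Xi_m$ lies in the span of the $k$ fixed polynomials $(e^{q_i})_m$. Fact~\ref{fact:poly}(d) thus gives, with probability $0.99$,
\begin{equation}\label{eq:xi}
\E_z\|\Xi_m(z)\|_\fr^2\le C\eta^2\qquad(m<N-2).
\end{equation}

We draw two conclusions. First, expand $\Xi_m$ in an orthonormal basis of the span of the $E_i$, which has dimension at most $k$. Fact~\ref{fact:poly}(a,c) then gives $\|z^\top\Xi_m(z)z\|\le C\eta$.

Second, $(e^{q_i})_2=\frac12z^\top(S_i+\mu_i\mu_i^\top)z$. So the case $m=2$ of \eqref{eq:xi} says that $\sum_iw_i(S_i+\mu_i\mu_i^\top)\otimes E_i$ has Frobenius norm at most $C\eta$. Apply $\Psi$ to the first factor. Since $\mu_i\mu_i^\top\in\cK$, we get $\|\sum_iw_iE_i\otimes E_i\|_\fr\le C\eta$. This is a positive semidefinite operator of rank at most $k$, so its trace satisfies
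\[
\sum_iw_i\|E_i\|_\fr^2\le C\eta .
\]
Now expand $e^{q_i'}=e^{q_i}\exp(-\frac12z^\top E_iz)$. The degree-$m$ part of $F'-F$ is
\[
-\tfrac12z^\top\Xi_{m-2}(z)z+\sum_iw_i\sum_{2\le l\le m/2}\frac{(-\frac12z^\top E_iz)^l}{l!}\,(e^{q_i})_{m-2l},
\]
where $\Xi_{m-2}=0$ for $m<2$. The first term has norm at most $C\eta$. The second has norm at most $C\sum_iw_i\|E_i\|_\fr^2\le C\eta$, by Fact~\ref{fact:poly}(a). This proves \eqref{eq:step1}.

\medskip\noindent\textbf{Step 2: the low-rank parts.}
Condition on $z_1,\dots,z_k$. Write $S_i'=W_i+L_i$ with $W_i\in\cW$ and $L_i\in\cK$. Each $L_i$ has rank at most $6k^2$. So the $\mu_i$ and the ranges of the $L_i$ span a space $\cY'$ of dimension at most $t$. We separate the two kinds of terms by setting
\[
\Phi(y,z)=\sum_iw_i\exp\Big(\mu_i\cdot y+\tfrac12y^\top L_iy+\tfrac12z^\top W_iz\Big).
\]
For a function $R(y,z)$, write $R^\circ(z)=R(z,z)$, and let $\partial_v$ be the derivative in $y$ along $v$. Then $\Phi^\circ=F'$. The mixture we are looking for is $F''(z)=\Phi(\Pi z,z)$, whose parameters are
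\[
q_i''=(\Pi\mu_i,\ W_i+\Pi L_i\Pi)\in\cT .
\]

Let $\ell(y)$ list the coordinates of $y$ along an orthonormal basis of $\cY'$. Let $b_j(z)=\frac12z^\top V_jz$, where the $V_j$ form a basis of $\cW$. Let $\cP$ be the set of polynomials $R=\widetilde R(\ell(y),b(z))$, where $\widetilde R$ has degree less than $N$ when each $b_j$ is counted twice. This set is closed under every $\partial_v$. It contains $\Phi_m$, the part of $\Phi$ of total degree $m<N$.

For $R\in\cP$, fix such a representation and put $W_R(z)=\sum_j\frac{\partial\widetilde R}{\partial b_j}(\ell(z),b(z))V_j$. This matrix lies in the complex span of $\cW$. The chain rule gives
\begin{align}
v\cdot\nabla R^\circ(z)&=(\partial_vR)^\circ(z)+v^\top W_R(z)z,\label{eq:grad}\\
\operatorname{rank}\big(\nabla^2R^\circ(z)-W_R(z)\big)&\le t+\dim\cW\le\rho/2 .\label{eq:hess}
\end{align}
Indeed, the remaining part of the Hessian factors through the Jacobian of $(\ell,b)$.

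Let $v\perp U$ be a real unit vector. Apply \eqref{eq:grad} to $R=\Phi_m$ at $z_j'$. By the definition of $U$, both $v^\top W_R(z_j')z_j'$ and $v\cdot\nabla\widehat F_m(z_j')$ vanish. Hence
\[
|(\partial_v\Phi_m)^\circ(z_j')|\le|\nabla(F'_m-\widehat F_m)(z_j')| .
\]
By \eqref{eq:step1} and Markov's inequality, with probability $0.99$ the right side is at most $C\eta$ for all $j$ and $m$. The polynomial $(\partial_v\Phi_m)^\circ$ depends linearly on the projection of $v$ onto $\cY'$, so it lies in a fixed space of dimension at most $t$. By Fact~\ref{fact:poly}(d), with probability $0.99$,
\begin{equation}\label{eq:first}
\|(\partial_v\Phi_m)^\circ\|\le C\eta\qquad\text{for all }m<N\text{ and all unit }v\perp U .
\end{equation}
Assume also the event of Lemma~\ref{lem:range}. All these events hold together with probability at least $0.95$. The next claim extends \eqref{eq:first} to higher derivatives.

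\begin{claim}\label{cl:der}
For every $R\in\cP$ and every real unit vector $v\perp U$, we have $\|(\partial_vR)^\circ\|\le C\|R^\circ\|$.
\end{claim}
\begin{proof}
The real and imaginary parts of a complex matrix of rank at most $\rho/2$ have rank at most $\rho$. So \eqref{eq:hess} shows that the real and imaginary parts of $W_R(z)$ have $\tail_\rho$ at most $\|\nabla^2R^\circ(z)\|_\fr$. Both parts lie in $\cW$. By Lemma~\ref{lem:range}, the vector $h(z)=W_R(z)v$ satisfies $|h(z)|\le C\|\nabla^2R^\circ(z)\|_\fr$ for every $z$. Fact~\ref{fact:poly}(c) gives $\E|h|^2\le C\|R^\circ\|^2$.

The polynomial map $h$ takes values in the complex span of $\cW v$, which has dimension at most $2kN$. Expanding in a real orthonormal basis of $\cW v$ and using Fact~\ref{fact:poly}(a), we get $\|h(z)\cdot z\|\le C\|R^\circ\|$. Also $\|v\cdot\nabla R^\circ\|\le C\|R^\circ\|$. The claim now follows from \eqref{eq:grad}.
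\end{proof}

Let $v_1,\dots,v_{t'}$, with $t'\le t$, be an orthonormal basis of $(I-\Pi)\cY'$. The vectors $\Pi z$ and $z-\sum_a(v_a\cdot z)v_a$ have the same inner product with every vector of $\cY'$. Taylor's formula in $y$ therefore gives
\[
F''_m(z)-F'_m(z)=\sum_{0<|\alpha|\le m}\frac{(-1)^{|\alpha|}}{\alpha!}\prod_a(v_a\cdot z)^{\alpha_a}\cdot\Big(\prod_a\partial_{v_a}^{\alpha_a}\,\Phi_m\Big)^{\circ}(z).
\]
In each term, the last factor has norm at most $C\eta$, by \eqref{eq:first} and repeated use of Claim~\ref{cl:der}. So $\|F''_m-F'_m\|\le C\eta$. With \eqref{eq:step1}, this proves the bound on $F''_m-F_m$.

It remains to bound $|q_i''|$. We have $W_i+\Pi L_i\Pi=\Pi S_i'\Pi+(W_i-\Pi W_i\Pi)$. Since $L_i$ has rank at most $\rho$,
\[
\|W_i-\Pi W_i\Pi\|_\fr\le2\|(I-\Pi)W_i\|_\fr\le C\tail_\rho(W_i)\le C\|S_i'\|_\fr\le C\|S_i\|_\fr .
\]
Hence $|q_i''|\le C|q_i|$.
\end{proof}

\subsection{Rounding: Proof of Theorem~\ref{thm:round}}\label{sec:round}

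\paragraph{The procedure \textsc{Round}.} For each set $J\subseteq[k]$ and each $j\in J$, take $B_j$ as the reference Gaussian and compute the parts of degree less than $N$ of the transform of $f_J$. Run Algorithm~\ref{alg:sub} on them $O(\log(k/\delta))$ times. For each returned $\cT$, take an $\eta$-net of $\{q\in\cT:|q|\le c_0\}$ and record the corresponding Gaussians. The candidates are all mixtures of at most $k$ recorded Gaussians whose weights are multiples of $1/\lceil1/\eta\rceil$. There are at most $C\eta^{-\poly(k,D)}\log^k(k/\delta)$ candidates.

For a candidate $H$, let $\nu$ be the average of the Gaussians of the $(2k,D)$-sum $f-H$. Then $\|f-H\|_1=\E_\nu|(f-H)/\nu|$. By Lemma~\ref{lem:norm}, the variance of this random variable is at most $C$ times its squared mean. So we can estimate all these distances within a factor $2$ by sampling, with total failure probability $\delta/2$. We return the candidate with the smallest estimate.

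\paragraph{Analysis.} It suffices to show that some candidate is $C\eta$-close to $M$. We may assume that $\eta$ is below a small constant. Let $\Delta\le\Delta_0$ be a sufficiently small constant, and consider the $\Delta$-clusters $I$ of the $(2k,D)$-sum $f-M$. Write $f_I$ and $M_I$ for the terms of $f$ and $M$ in cluster $I$. Lemma~\ref{lem:indep} gives
\[
\sum_I\|f_I-M_I\|_1\le C\eta .
\]
In particular, the clusters containing no $B_j$ carry total weight at most $C\eta$ in $M$.

Fix a cluster $I$ that contains some $B_j$, and use $B_j$ as the reference. All Gaussians in $I$ are within distance $2k\Delta$ of $B_j$. Hence the components of $M_I$ have $|q_i|\le C\Delta$, and $[f_I-M_I]_{B_j}\le C\eta$ by Lemma~\ref{lem:local}. So Proposition~\ref{prop:reduce} applies to the runs in which $J$ indexes the terms of $f_I$. With probability at least $1-\delta/2$, one run succeeds for every such cluster.

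A successful run provides parameters $q_i''\in\cT$ with $|q_i''|\le C\Delta$, where $C$ does not depend on $\Delta$. For small $\Delta$, they satisfy $|q_i''|\le c_0$ and define Gaussians within distance $r_0/4$ of $B_j$. Let $M_I''$ be their combination with the weights of $M_I$. By Lemma~\ref{lem:local},
\[
\|M_I''-M_I\|_1\le C[M_I''-M_I]_{B_j}\le C\eta .
\]
Sum these over the clusters, and assign the omitted weight to any one component. The result is a $k$-GMM within $C\eta$ of $M$. Moving its parameters to the nets and its weights to the grid costs another $C\eta$, by Fact~\ref{fact:dist}. This produces a candidate as required. \qed

\section{Proof of Theorem~\ref{thm:main}}\label{sec:main}

By Lemma~\ref{lem:vc}, with probability at least $1-\delta/3$ the clean sample is $\eps$-faithful to $M$. Then $P_0$ is $2\eps$-faithful to $M$, whatever the adversary does. We condition on this event. All remaining randomness belongs to the algorithm.

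\paragraph{A gap in the weights.} One of the $k+1$ intervals $(\eps\Gamma^j,\eps\Gamma^{j+1}]$, $0\le j\le k$, contains no weight of $M$. Fix this $j$, and let $\theta=(2k+3)\eps\Gamma^j$ as in Algorithm~\ref{alg:main}. Delete the components of weight at most $\eps\Gamma^j$ and renormalize. Since $\eps$ is small, some component remains. The resulting mixture $M'$ satisfies
\[
\|M-M'\|_1\le2k\eps\Gamma^j,\qquad\text{and all its weights are at least }w:=\frac{\Gamma\theta}{2k+3}.
\]
Write $M'_\sigma=M'*\gamma_\sigma$. This is a $k$-GMM with the same weights as $M'$.

\paragraph{The noise schedule.} The inner loop has $s=O((d/\eps)\log(\kappa d/\eps))$ iterations. Apply Fact~\ref{fact:dist}(a,b) to each component. For suitable constants in the algorithm, this shows three things:
\begin{itemize}
\item for the initial $\sigma$, $\|M'_\sigma-\gamma_\sigma\|_1\le\eps$;
\item each decrease of $\sigma$ changes every covariance by $O(c\eps/\sqrt d)$ in relative Frobenius norm, and so changes $M'_\sigma$ by at most $\eps$ in $L^1$;
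\item for the final $\sigma$, $\|M'_\sigma-M'\|_1\le\eps$.
\end{itemize}
In each iteration we take $C(v+\log(10s))/\eps^2$ fresh draws to form $P$. We run \textsc{Filter} and \textsc{Round} with failure probability $1/(10s)$ each.

\begin{lemma}\label{lem:induction}
Let $C_3\ge1$ be the constant of Theorem~\ref{thm:round}, and let $\eta=C_1C_3\Lambda^3\theta$, where we may assume $C_1\ge1$. In a pass with the above $j$, with probability at least $1/2$, we have $\|H-M'_\sigma\|_1\le\eta$ after every iteration.
\end{lemma}
\begin{proof}
The bound holds initially. Suppose that it holds before an iteration. After $\sigma$ is decreased, $\|H-M'_\sigma\|_1\le2\eta$. Recall that $\Gamma=C_2\Lambda^6$. If $C_2$ is large enough, then $w\ge C\eta$ and $C\eta^2/w\le\theta$. By Lemma~\ref{lem:approx}, $M'_\sigma$ is within $\theta$ of a $(k,D)$-sum on the components of $H$.

By Lemma~\ref{lem:vc}, except with probability $1/(10s)$, $P$ is $3\eps$-faithful to $M*\gamma_\sigma$. It is then $\theta$-faithful to $M'_\sigma$. Also $C_1\Lambda^3\theta<1/4$, because $\eps$ is small. So Assumption~\ref{ass} holds with target $M'_\sigma$.

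Lemma~\ref{lem:filter} gives $\|f-M'_\sigma\|_1\le C_1\Lambda^3\theta$, and Theorem~\ref{thm:round} restores the bound $\eta$. A union bound over the $s$ iterations completes the proof.
\end{proof}

The pass is repeated $O(\log(1/\delta))$ times. So with probability at least $1-\delta/3$, the list contains a $k$-GMM $H^*$ with
\[
\dtv(H^*,M)\le\zeta:=\eta+\eps+2k\eps\Gamma^j\le C\Lambda^3\Gamma^k\eps\le C_k\,\eps\log^{\poly(k)}(1/\eps).
\]
Passes with other values of $j$ obey the same time bound. If their semidefinite program is infeasible, they return an arbitrary Gaussian.

\paragraph{Selection.} We use the minimum distance test \cite[Chapter 6]{DL01}. For $H,H'$ in the list, the set $\{H>H'\}$ lies in $\cA$. By sampling, estimate the mass of each such set under each member of the list to accuracy $\eps$, with total failure probability $\delta/3$. Return the member $\widehat M$ whose largest estimated disagreement with $P_0$ is smallest.

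On these sets, $H^*$ disagrees with $P_0$ by at most $\zeta+2\eps$. So $\widehat M$ disagrees by at most $\zeta+4\eps$. Taking the set $\{\widehat M>H^*\}$ gives $\dtv(\widehat M,H^*)\le2\zeta+6\eps$, and hence $\dtv(\widehat M,M)\le3\zeta+6\eps$.

The sample bound comes from Lemma~\ref{lem:vc}. Each iteration takes time $C_k(d/\eps)^{\poly(k)}\poly(s,\log(1/\delta))$, which gives the stated running time. \qed

\section{Application to Proper Learning Without Outliers}\label{sec:app}

The sample bounds in \cite{MV10,BDJ22} are polynomial in the inverse accuracy, with an exponent that depends on $k$. Theorem~\ref{thm:main} reduces this exponent to $2$, which is optimal even for one Gaussian.

\begin{corollary}
Let $M$ and $\kappa$ be as in Theorem~\ref{thm:main}, and let $\alpha\in(0,1/2)$. From $C_k(d+1)^{\poly(k)}\alpha^{-2}\log^{\poly(k)}(1/\alpha)$ clean samples, one can find a $k$-GMM within total variation distance $\alpha$ of $M$ with probability $0.99$, in time $C_k(d/\alpha)^{\poly(k)}\poly(\log\kappa)$.
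\end{corollary}
\begin{proof}
A clean sample is $\eps$-corrupted for every $\eps$. Apply Theorem~\ref{thm:main} with $\eps=c\alpha/\log^{b}(1/\alpha)$, where $b$ is the exponent of the logarithm in that theorem.
\end{proof}

\appendix

\section{Univariate Results}

Let $g_i(t)=a_it+b_it^2$ for $i\le K$, with complex coefficients. In this section $\phi=\sum_ip_ie^{g_i}$, where the $p_i$ are complex polynomials of degree at most $D$. We write $\phi_I$ for a partial sum, and $|\phi|_N=\max_{j<N}|\phi^{(j)}(0)|$. We use the standard fact that the functions $t^je^{g}$, over all $j$ and distinct polynomials $g$ with $g(0)=0$, are linearly independent.

\begin{lemma}[Growth]\label{lem:growth}
If $L\ge1$, $|a_i|\le L$ and $|b_i|\le L^2$ for all $i$, then $|\phi(t)|\le Ce^{CL^2|t|^2}|\phi|_N$ for all $t\in\C$.
\end{lemma}
\begin{proof}
Substituting $t/L$ for $t$ does not increase $|\phi|_N$, so we may assume $L=1$.

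The operator $\partial-g_i'$ differentiates the polynomial multiplying $e^{g_i}$, and raises the degree of each other polynomial by at most one. Apply it $(D+1)2^{i-1}$ times, for $i=1,\dots,K$ in turn. This gives a chain $\phi_0=\phi,\phi_1,\dots,\phi_{N_0}=0$, where $N_0=(D+1)(2^K-1)$. Each step has the form $\phi_l=\phi_{l-1}'-g'\phi_{l-1}$, so
\[
\phi_{l-1}(t)=e^{g(t)}\Big(\phi_{l-1}(0)+\int_0^te^{-g}\phi_l\Big),\qquad|\phi_{l-1}(0)|\le C|\phi|_{N_0}.
\]
Backward induction proves the lemma with $N_0$ in place of $N$.

It remains to show that $|\phi|_{N_0}\le C|\phi|_N$. We use a Wronskian argument in the style of \cite{VP75}. Suppose that the inequality fails along a sequence of parameters and functions $\phi_n$. Let $V_n$ be the span of the corresponding functions $t^je^{g_i}$ with $j\le D$. Passing to a subsequence, the parameters converge and $\dim V_n$ is a constant $m\le K(D+1)$.

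The first $N_0$ derivatives at $0$ define an inner product on $V_n$. Normalize $\phi_n$ and complete it to an orthonormal basis. By the bound already proved and Montel's theorem, a subsequence of these bases converges locally uniformly to linearly independent entire functions. The first of them vanishes to order at least $N$ at $0$. So their Wronskian is not identically zero, and it vanishes at $0$ to order at least $N-m+1$.

On the other hand, the Wronskian of any basis of $V_n$ is the exponential of a quadratic with bounded coefficients, times a polynomial of degree at most $mD+m(m-1)/2$. The limit has the same form. This is a contradiction, since $mD+m(m-1)/2<N-m+1$ for $N=2K^2(D+1)^2$.
\end{proof}

\begin{lemma}[Separation]\label{lem:sep}
Let $|a_i|,|b_i|\le L$ for all $i$, and let $0<\Delta\le1$. Suppose that $|a_i-a_j|+|b_i-b_j|\ge\Delta$ whenever $i\in I$ and $j\notin I$. Then $|\phi_I|_N\le C_L\Delta^{-KN}|\phi|_N$.
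\end{lemma}
\begin{proof}
We first show that, for fixed $L$ and $\Delta$, the ratio $|\phi_I|_N/|\phi|_N$ is bounded. Otherwise, take a sequence along which it diverges, with $I$ fixed and the parameters convergent. Group the indices according to the limit $g$ of $g_i$. Each group lies inside $I$ or outside it. Scale so that the largest group sum has $|\cdot|_N=1$. Then $|\phi|_N\to0$, and so $\phi\to0$ locally uniformly by Lemma~\ref{lem:growth}.

Along a subsequence the group sums converge locally uniformly, and not all limits are zero. The annihilating operator from the previous proof passes to the limit. Hence the limit for the group of $g$ is annihilated by $(\partial-g')^{N_0}$, so it is a polynomial times $e^g$. These limits sum to zero, contradicting linear independence.

To find the dependence on $\Delta$, use the metric $\varrho(i,j)=|a_i-a_j|+|b_i-b_j|^{1/2}$. It is at least $\Delta$ across $I$. Let $X$ be a set of indices meeting both $I$ and its complement, and let $h\in[\Delta,C_L]$ be its diameter. Then $X$ splits into nonempty parts $X',X''$ at distance at least $h/K$.

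Multiply by $e^{-g_i}$ for some $i\in X$, and substitute $t/h$ for $t$. The parameters in $X$ are now bounded by $1$, and the two parts are separated by at least $1/(4K^2)$ in the sense of the lemma. The multiplication changes $|\cdot|_N$ by a factor of at most $C_L$, and the substitution multiplies the $j$-th derivative by $h^{-j}$. So the first part of the proof gives
\[
|\phi_{X'}|_N,\ |\phi_{X''}|_N\le C_L\Delta^{-N}|\phi_X|_N .
\]
Start from $X=[K]$ and split until every part lies inside or outside $I$. The depth is less than $K$. Summing over the parts inside $I$ proves the lemma.
\end{proof}

\section{Omitted Proofs from Section~\ref{sec:prelim}}\label{app:sums}

\subsection{Proof of Fact~\ref{fact:dist}}\label{app:dist}

We have $H_G=\left(\begin{smallmatrix}\Sigma+\mu\mu^\top&\mu\\\mu^\top&1\end{smallmatrix}\right)$, and $\Sigma^{-1}$ is the upper left block of $H_G^{-1}$.

For (a), the spectra of $H_G$ and $H_{G'}$ lie in $[e^{-R},e^R]$. So $\dist(G,G')$ is comparable to $\|H_G-H_{G'}\|_\fr$. Since $|\mu|^2,|\mu'|^2\le e^R$, this is comparable to $|\mu-\mu'|+\|\Sigma-\Sigma'\|_\fr$. The second statement follows from the formula for $H_G$.

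For (b) and (c), assume $G'=\gamma$ and $\Sigma=\mathrm{diag}(\lambda_j)$. Part (b) is trivial if $\dist(G,\gamma)>1$. Otherwise it follows from (a), Pinsker's inequality, and $\mathrm{KL}(G\|\gamma)=\frac12|\mu|^2+\frac12\sum_j(\lambda_j-1-\log\lambda_j)$. For (c),
\[
\int\min(G,\gamma)\le\int\sqrt{G\gamma}=\prod_j\Big(\frac{2\sqrt{\lambda_j}}{1+\lambda_j}\Big)^{1/2}\exp\Big(-\frac{\mu_j^2}{4(1+\lambda_j)}\Big).
\]
If this exceeds $\omega$, then all $\lambda_j$ lie in $[1/C_\omega,C_\omega]$, and consequently $|\mu|^2+\sum_j(\lambda_j-1)^2\le C_\omega$. So $\|H_G^{-1}\|_\op$ and $\|H_G-I\|_\fr$ are bounded, and hence so is $\dist(G,\gamma)$. \qed

\subsection{Proof of Lemma~\ref{lem:local}}

Take $B=\gamma$ and $g=f/\gamma$. For small $r_0$, we have $g\in L^2(\gamma)$. By Nelson's hypercontractive inequality \cite[Chapter 5]{Jan97},
\[
\|g\|_{L^u(\gamma)}^2\le\sum_m(u-1)^m\|F_m\|^2\le\E|F(\sqrt u\,z)|^2 .
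\]
For fixed $z$, apply Lemma~\ref{lem:growth} to $\phi(t)=F(t\sqrt u\,z)$ at $t=1$. The parameters are $a_j=\sqrt u\,\mu_j\cdot z$ and $b_j=\frac u2z^\top S_jz$. With $\xi=\sum_j(|a_j|^2+|b_j|)$, we obtain
\[
|F(\sqrt u\,z)|\le Ce^{C\xi}\,u^{N/2}\sum_{m<N}|F_m(z)| .
\]
We have $|q_j|\le Cr_0/u$, so Fact~\ref{fact:poly}(a,c) gives $(\E\xi^l)^{1/l}\le Cr_0l$ for all $l\ge1$. Hence $\E e^{4C\xi}\le2$ if $r_0$ is small. Cauchy--Schwarz and Fact~\ref{fact:poly}(a) now yield $\|g\|_{L^u(\gamma)}\le Cu^{N/2}[f]_\gamma$.

The hypothesis also holds with $u=4$. Thus $[f]_\gamma\le\|g\|_{L^2}\le\|g\|_{L^4}\le C[f]_\gamma$. Combining this with $\|g\|_{L^1}\le\|g\|_{L^2}\le\|g\|_{L^1}^{1/3}\|g\|_{L^4}^{2/3}$ proves the second claim. \qed

\subsection{Proof of Lemma~\ref{lem:indep}}

\paragraph{Changing the reference.} Let $\dist(G,\gamma)\le R$, let $e^q$ be the transform of $G$, and let $\deg p\le2N$. Expanding $p^2$ in Hermite polynomials and using Fact~\ref{fact:poly}(a),
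\begin{equation}\label{eq:change}
\int p^2G\le\|p^2\|_{L^2(\gamma)}\Big(\sum_{m\le4N}\|(e^q)_m\|^2\Big)^{1/2}\le C_R\|p\|_{L^2(\gamma)}^2 .
\end{equation}
By symmetry and \eqref{eq:moment}, the norms $[\cdot]_G$ and $[\cdot]_\gamma$ agree up to a factor $C_R$.

\paragraph{The bounded case.} Suppose that all Gaussians of $f$ are within distance $R$ of $\gamma$. Fix a $\Delta$-cluster $I$, and let $F$ and $F^I$ be the transforms of $f$ and $f_I$. For a given $z$, put $\phi(t)=F(tz)$, whose parameters are $a_j=\mu_j\cdot z$ and $b_j=\frac12z^\top S_jz$. By Markov's inequality, Fact~\ref{fact:dist}(a) and Fact~\ref{fact:poly}(b), there is a $z$ for which all of the following hold:
\begin{itemize}
\item $|a_j|,|b_j|\le C_R$ for all $j$, and $|\phi|_N\le C[f]_\gamma$;
\item $|a_i-a_j|+|b_i-b_j|\ge|q_i(z)-q_j(z)|\ge c_R\Delta$ for $i\in I$ and $j\notin I$;
\item $C|\phi_I|_N\ge|\sum_{m<N}F^I_m(z)|\ge c[f_I]_\gamma$.
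\end{itemize}
Lemma~\ref{lem:sep} gives $[f_I]_\gamma\le C_R\Delta^{-KN}[f]_\gamma$.

Let $B_I$ be a Gaussian in $I$, and let $\mathsf S=\sum_I\|f_I\|_1$. Each cluster has diameter at most $K\Delta\le r_0/4$. By Lemma~\ref{lem:local} and the change of reference,
\[
\mathsf S\le C\sum_I[f_I]_{B_I}\le C_R\Delta^{-KN}[f]_\gamma .
\]
Now let $\deg p<N$ and $\|p\|_{L^2(\gamma)}\le1$. By Lemma~\ref{lem:local} and \eqref{eq:change}, $\int|f_I|p^2\le\|f_I/B_I\|_{L^2(B_I)}\|p^2\|_{L^2(B_I)}\le C_R\|f_I\|_1$. Cauchy--Schwarz gives $\int fp\le C_R(\|f\|_1\mathsf S)^{1/2}$, and by \eqref{eq:moment} this bounds $[f]_\gamma$. Substituting and rearranging, we get $\mathsf S\le C_R\Delta^{-A}\|f\|_1$.

\paragraph{The general case.} Define $R_0=\Delta_0$ and $R_{s+1}=\max(R_s,R(\omega_s))$, with $R(\cdot)$ from Fact~\ref{fact:dist}(c). Here $\omega_s$ is a small constant, chosen below in terms of $K,D,R_s$. The number of $R_s$-clusters is nonincreasing in $s$ and lies in $[1,K]$. So for some $s<K$ the $R_s$-clusters coincide with the $R_{s+1}$-clusters. Call them \emph{groups}. A group has diameter at most $KR_s$, and different groups are at distance at least $R_{s+1}$.

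Partition $\R^d$ into sets $\Omega_X$, one for each group $X$, according to which group contains the Gaussian of largest density. Every Gaussian in $X$ gives mass at most $K\omega_s$ to the complement of $\Omega_X$. Let $I$ range over the $\Delta_0$-clusters inside $X$. By Cauchy--Schwarz, Lemma~\ref{lem:local} and the bounded case,
\[
\int_{\R^d\setminus\Omega_X}|f_X|\le C\sqrt{K\omega_s}\sum_I\|f_I\|_1\le C_{KR_s}\Delta_0^{-A}\sqrt{\omega_s}\,\|f_X\|_1 .
\]
Choose $\omega_s$ so that the right side is at most $\frac14\|f_X\|_1$. Then
\[
\|f\|_1\ge\sum_X\Big(\|f_X\|_1-2\int_{\R^d\setminus\Omega_X}|f_X|\Big)\ge\frac12\sum_X\|f_X\|_1 .
\]
Every $\Delta$-cluster lies inside a group, and $KR_K$ depends only on $K$ and $D$. Applying the bounded case to each $f_X$ finishes the proof. \qed

\subsection{Proofs of Lemmas~\ref{lem:norm} and~\ref{lem:approx}}

\begin{proof}[Proof of Lemma~\ref{lem:norm}]
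Take $\Delta=r_0/(Ku)$, and pick a Gaussian $B_I$ in each $\Delta$-cluster. Since $\nu\ge B_I/K$, Lemma~\ref{lem:local} gives
\[
\|f_I/\nu\|_{L^u(\nu)}\le K\|f_I/B_I\|_{L^u(B_I)}\le Cu^{N/2}\|f_I\|_1 .
\]
Sum over $I$, and apply Lemma~\ref{lem:indep} together with $N/2\le A$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:approx}]
We first expand one Gaussian around another. Let $G$ have transform $e^q$, and let $r=\dist(G,\gamma)>0$ be small. Put $u=c/r\ge1$ for a small absolute constant $c$. As in the proof of Lemma~\ref{lem:local},
\[
\sum_mu^m\|(e^q)_m\|^2\le\E\exp\big(2\sqrt u\,|\mu\cdot z|+u|z^\top Sz|\big)\le C .
\]
Let $p$ be the Hermite expansion of $G/\gamma$ truncated at degree $D$. Then $\|G-p\gamma\|_1\le Cu^{-D/2}\le Cr^{D/2}$. This bound is trivial when $r=0$.

Now write $M=\sum_iw_iG_i$ and $A_0=A(2k,0)$. Let $C'$ be the constant of Lemma~\ref{lem:indep} for $(2k,0)$-sums. Fix $i$ and put $\Delta=(2C'\eta/w_i)^{1/A_0}$, which is small because $w\ge C\eta$. By that lemma, each $\Delta$-cluster of $H-M$ has $L^1$ norm at most $w_i/2$. A cluster that contained $G_i$ and no component of $H$ would have norm at least $w_i$. So some component $B$ of $H$ is within distance $2k\Delta$ of $G_i$.

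Since $D=4A_0$, the first paragraph gives a polynomial $p_i$ of degree at most $D$ with
\[
w_i\|G_i-p_iB\|_1\le Cw_i\Delta^{2A_0}\le C\eta^2/w .
\]
Summing over $i$ proves the lemma.
\end{proof}

\end{document}
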